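\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\pf}{\noindent{\bf Proof}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf The kinetic limit and the phase diagram of\\[3pt]
planar perturbations of the voter model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study finite-range spin systems on $\Z^2$ whose rates lie within $\e$ of those of the voter model, and for which both constant configurations are traps. On a time scale between $\e^{-1}|\log\e|$ and $\e^{-1}|\log\e|^3$, we show that the local density solves a reaction-diffusion equation with a cubic reaction term. Outside thin critical windows, this term decides whether the two types coexist or one takes over. This brings to the plane the theory of Cox, Durrett and Perkins for dimension at least three. In particular, the coexistence region found by Cox, Merle and Perkins for the planar Lotka--Volterra model is asymptotically sharp.
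\end{abstract}

\section{Introduction}

Two species that compete for the same ground are often almost evenly matched. An exact match is described by the voter model, in which each site of a lattice repeatedly adopts the type of a random neighbour. Small differences of fitness perturb this dynamics, and one would like to know whether the perturbation lets both species persist or drives one of them out. Cox, Durrett and Perkins \cite{CDP} answered this question for a wide class of models on $\Z^d$ with $d\ge3$. They proved that the rescaled local density solves an equation
\begin{equation}\label{pde}
\frac{\partial v}{\partial t}=\frac{\sigma^2}{2}\Delta v+f(v),
\end{equation}
where $f$ is an average over the stationary laws of the voter model. They then deduced coexistence or extinction from the behaviour of (\ref{pde}).

The plane is the natural setting in ecology, but it lies outside this theory, because the planar voter model has no non-trivial stationary law. The existing planar results \cite{CP1,CMP,CP2} follow a sparse population, which converges to super-Brownian motion. They give survival and coexistence for monotone models. To our knowledge, the planar versions of the limit theorem and of the extinction theorem of \cite{CDP} have remained open. We prove both here. The reaction term turns out always to have the form
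\begin{equation}\label{cubic}
f(v)=v(1-v)\big(a+b(1-2v)\big).
\end{equation}

Here is the model. Let $p$ be a symmetric, irreducible, finitely supported probability on $\Z^2$, with $p(0)=0$ and covariance matrix $\sigma^2I$. We write $p_t$ for the kernel of the rate one walk with steps $p$, and $\Delta_p$ for its generator. For $\xi\in\{0,1\}^{\Z^2}$, put $\theta_x\xi=\xi(x+\cdot)$, and let $\xi^x$ be $\xi$ with the value at $x$ changed. The process $\xi_t$ has generator
\begin{equation}\label{gen}
\LL F(\xi)=\sum_x\big[c_0(x,\xi)+\e h(\theta_x\xi)\big]\big(F(\xi^x)-F(\xi)\big),
\end{equation}
where
\begin{itemize}
\item $c_0(x,\xi)=\sum_yp(y)\one\{\xi(x+y)\ne\xi(x)\}$ is the voter rate;
\item $h$ takes values in $[-1,1]$ and depends only on the sites of a fixed finite set $\cN\ni0$;
\item $h$ vanishes on the constant configurations $\underline0$ and $\underline1$, and the rates in (\ref{gen}) are non-negative.
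\end{itemize}
The function $h$ may depend on $\e$. No monotonicity or symmetry is assumed. We set $\ell=|\log\e|$.

Let $\LL_0$ and $P_t$ be the generator and semigroup of the voter model. For a finite set or list of sites $A$, put $\chi_A(\xi)=\prod_{x\in A}(1-2\xi(x))$. Start independent walks from the points of a set $A$, remove any two when they meet, and let $A_t$ be the set of positions of those that remain. The usual duality \cite{Li} gives $P_t\chi_A=\E\chi_{A_t}$. By Theorem \ref{pot} below, the limits
\begin{equation}\label{K}
K(A)=\begin{cases}
\lim_{t\to\infty}(\log t)\,\PP(|A_t|\ge2)&\text{if $|A|$ is even},\\
\lim_{t\to\infty}(\log t)^3\,\PP(|A_t|\ge3)&\text{if $|A|$ is odd}
\end{cases}
\end{equation}
exist and are finite. The perturbation adds $\e d$ to the drift of $\xi(0)$, where
\[
d(\xi)=(1-2\xi(0))h(\xi)=\sum_{A\subseteq\cN}\hat d(A)\chi_A(\xi).
\]
We define
\begin{equation}\label{Theta}
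\Theta_2=-4\sum_{|A|\text{ even}}\hat d(A)K(A),\qquad
\Theta_3=-4\sum_{|A|\text{ odd}}\hat d(A)K(A).
\end{equation}

Recurrence explains why just these two constants matter. In the plane, $n$ walks avoid one another until time $t$ with probability of order $(\log t)^{-\binom n2}$. The part of $d$ that is even under exchange of the types is felt through two surviving walks, so it is damped by a factor $\ell^{-1}$. The odd part needs three, and is damped by $\ell^{-3}$. Larger groups are negligible. We therefore consider sequences $\e\to0$, with perturbations $h$ and time scales $T$, such that
\begin{equation}\label{hyp}
1\le\e T\le2\ell^3,\qquad \e T\ell^{-1}\Theta_2\to a,\qquad \e T\ell^{-3}\Theta_3\to b
\end{equation}
for some real $a$ and $b$. With $\tau=\e^{-1}\ell^{-20}$, the local density is
\[
u(t,y)=(p_\tau*\xi_{Tt})\big(\lfloor\sqrt T\,y\rfloor\big),\qquad t\ge0,\ y\in\R^2.
\]
We write $Q(r)=[-r,r]^2$. Our first theorem is the kinetic limit.

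\begin{theorem}\label{limit}
Assume (\ref{hyp}), and fix $\delta,R,t_*>0$. Let $v$ be the bounded solution of (\ref{pde})--(\ref{cubic}) with $v(0,\cdot)=u(0,\cdot)$. For all small $\e$, every initial configuration and every finite $\cZ\subset\Z^2$,
\[
\PP\Big(\sup_{[0,t_*]\times(z+Q(R))}|u-v|>\delta\ \text{ for every }z\in\cZ\Big)\le e^{-|\cZ|\sqrt\ell}.
\]
\end{theorem}

The second theorem concerns a fixed small $\e$ and all time. We say that {\it the types coexist} if each survives with positive probability from a single individual, and there is a translation invariant stationary law under which both almost surely occupy infinitely many sites. We say that {\it the $0$s take over} if the following two statements hold.
\begin{itemize}
\item From finitely many $1$s, the process almost surely reaches $\underline0$.
\item There is $c>0$ such that, from any configuration, almost surely either the process reaches $\underline1$, or $\xi_t$ vanishes on $\{|x|\le ct\}$ for all large $t$.
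\end{itemize}
The process cannot reach $\underline1$ if it starts with infinitely many $0$s. When a type takes over, every stationary law is carried by the two traps.

\begin{theorem}\label{phase}
For each $\eta>0$ there is $\e_0=\e_0(p,\cN,\eta)>0$ such that the following hold for all $\e<\e_0$ and all $h$.
\begin{enumerate}
\item[(i)] If $\ell^2|\Theta_2|\le\Theta_3-\eta$, the types coexist. The stationary law can be chosen with a density of $1$s within $\eta$ of $\frac12(1+\ell^2\Theta_2/\Theta_3)$.
\item[(ii)] If $\ell^2|\Theta_2|\ge\max\{\Theta_3,0\}+\eta$, the $0$s take over when $\Theta_2<0$, and the $1$s take over when $\Theta_2>0$.
\end{enumerate}
\end{theorem}

We give two applications. Let $\varrho_i(x)=\sum_yp(y)\one\{\xi(x+y)=i\}$. In the Lotka--Volterra model of Neuhauser and Pacala \cite{NP}, a $0$ flips at rate $\varrho_1(\varrho_0+\alpha_0\varrho_1)$ and a $1$ flips at rate $\varrho_0(\varrho_1+\alpha_1\varrho_0)$. Put
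\[
\e=\max_i|\alpha_i-1|,\qquad\bar\alpha=\frac{\alpha_0+\alpha_1}2,\qquad
\bar K=\sum_{x\ne y}p(x)p(y)K(\{0,x,y\}).
\]
It is shown in \cite{CMP} that $\bar K>0$.

\begin{cor}\label{LV}
Let $\eta>0$, and let $\e>0$ be small enough. The types coexist if
\[
\pi\sigma^2\ell^2|\alpha_0-\alpha_1|\le\bar K(1-\bar\alpha)-\eta\e.
\]
The type $i$ with the smaller $\alpha_i$ takes over if
\[
\pi\sigma^2\ell^2|\alpha_0-\alpha_1|\ge\bar K\max\{1-\bar\alpha,0\}+\eta\e.
\]
\end{cor}

In an evolutionary game with payoff matrix $(G_{ij})_{i,j\in\{0,1\}}$, the site $y$ has fitness $1+\e\sum_zp(z-y)G_{\xi(y)\xi(z)}$. Under death-birth updating, each site $x$ copies at rate one a site $y$, chosen with probability proportional to $p(y-x)$ times the fitness of $y$. Put $k=1/\sum_xp(x)^2$, which is the number of neighbours when $p$ is uniform.

\begin{cor}\label{game}
Let $\Sigma=(k+1)(G_{11}-G_{00})+(k-1)(G_{10}-G_{01})$. For all small $\e$, the $1$s take over if $\Sigma>0$, and the $0$s take over if $\Sigma<0$.
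\end{cor}

\noindent{\bf Remarks}
\begin{itemize}
\item The coexistence assertion of Corollary \ref{LV} is due to Cox, Merle and Perkins \cite{CMP}. The converse is new. It shows that the boundary of the coexistence region near $(1,1)$ is given by
\[
|\alpha_0-\alpha_1|\sim\frac{\bar K}{\pi\sigma^2}\,\frac{1-\bar\alpha}{\log^2(1-\bar\alpha)},\qquad\bar\alpha\uparrow1.
\]
It also covers the bistable case $\alpha_0,\alpha_1>1$ outside a still thinner region about the diagonal.
\item If the $1$s are cooperators, who pay a cost to give each neighbour a benefit, then $\Sigma>0$ means that the ratio of benefit to cost exceeds $k$. Corollary \ref{game} thus proves on $\Z^2$ the rule of Ohtsuki, Hauert, Lieberman and Nowak \cite{OHLN}. The rule was proved for $d\ge3$ in \cite{CDP}, and for fixation probabilities on a fixed finite regular graph in \cite{Ch}. In contrast with $d\ge3$, a fixed planar game can show coexistence under arbitrarily weak selection only if $\Sigma=0$.
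\item Cox and Perkins \cite{CP2} treat a general class of asymptotically symmetric planar perturbations. Two- and three-walk constants like (\ref{Theta}) form the drift of their super-Brownian limit, and theirs is the closest earlier work to Theorem \ref{phase}(i). A drift of the form (\ref{cubic}) with $a=0$ was proposed on phenomenological grounds in \cite{ACDM}.
\item We make no claim about the long-time behaviour inside the windows that Theorem \ref{phase} omits. These contain the symmetric bistable models, with $\Theta_2=0>\Theta_3$.
\end{itemize}

Our method comes from the work of Hammond and Rezakhanlou \cite{HR} on coagulating planar Brownian particles. They apply the generator to a functional built from the solution of a two-body Poisson equation. This exchanges a short-range interaction for a product of smoothed densities, with a coefficient supplied by potential theory, and they call the exchange the Stosszahlansatz. Our corrector solves a Poisson equation for $\LL_0$, which duality turns into a problem for a few walks. Let $L=\ell^5\sqrt\tau$, and let $\omega$ be the probability on $\Z^2$ proportional to $e^{-|x|/L}$. For a bounded function $F$, let $[F]\in[0,\infty]$ be the least constant such that
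\[
\Big|\sum_x\omega(x)F(\theta_x\xi)\Big|\le[F]\sum_x\omega(x)\xi(x)\qquad\text{for every }\xi.
\]

\begin{prop}\label{stoss}
Assume (\ref{hyp}). There are a continuous function $U(\xi)$ and a kernel $\kappa\ge0$ with
\begin{equation}\label{Ubd}
|U(\xi)|\le\sum_y\kappa(y)\xi(y),\quad|U(\xi^y)-U(\xi)|\le\kappa(y),\quad\sum_y\kappa(y)e^{|y|/L}\le C\tau,
\end{equation}
such that
\begin{equation}\label{sz}
T\LL\big(\xi(0)+\e U\big)=T\Delta_p\xi(0)+f\big(p_\tau*\xi(0)\big)+\Err(\xi),
\end{equation}
where $|\Err|\le C\ell^3$ and $[\Err]\to0$.
\end{prop}

Two features go beyond the estimate of \cite{HR}. The expansion reaches the third order in $1/\ell$, where three-body terms appear. Also, the error is small {\it relative to the number of $1$s}, in every configuration. The identity therefore remains useful down to the last individual, and this is what yields extinction.

Section 2 proves Proposition \ref{stoss} and Theorem \ref{limit}. Section 3 proves Theorem \ref{phase} and the corollaries. The random walk asymptotics are left to Section 4, which is independent of the rest. The use of an auxiliary time shorter than $T$ by a power of the logarithm is borrowed from \cite{CP1,CMP}. The passage from a PDE to a block construction goes back to Durrett and Neuhauser \cite{DN}.

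\section{From the Stosszahlansatz to the kinetic limit}

Constants $C,c$ and error terms are uniform in the configuration, and $\e$ is always small. We use the local central limit theorem and the following standard bounds for the walk $X$ started at $0$ (see \cite{LL}):
\begin{equation}\label{rw}
\begin{gathered}
\|p_t(\cdot+z)-p_t\|_1\le C|z|t^{-1/2},\qquad\|\Delta_pp_t\|_1\le Ct^{-1},\\
p_t(x)\le C\min\{t^{-1},t|x|^{-4}\}\quad(t\ge1),\\
\E\exp\big(\lambda\sup\nolimits_{s\le t}|X_s|\big)\le Ce^{C\lambda^2t}\quad(0\le\lambda\le1).
\end{gathered}
\end{equation}

\subsection{Bounds on the seminorm}

Let $Y$ be a random list of boundedly many sites, and let $\|Y\|$ be the largest of their norms. We call $Y$ {\it localized} if $\E e^{\|Y\|/L}=1+O(\ell^{-5})$.

\begin{lemma}\label{semi}
(a) If $|F(\xi)|\le\sum_yg(y)\xi(y)$ with $g\ge0$, and $\bar g=\sum_yg(y)e^{|y|/L}$, then $[F]\le\bar g$ and $[F\circ\theta_z-F]\le(e^{|z|/L}-1)\bar g$.

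(b) $[P_\tau F]\le C[F]$.

(c) If $Y$ and $Y'$ are localized, and their laws are at total variation distance $\delta$, then $[\E\chi_Y-\E\chi_{Y'}]\le C(\delta+\ell^{-5})$.
\end{lemma}

\pf Part (a) follows from $|\omega(x+z)-\omega(x)|\le(e^{|z|/L}-1)\omega(x)$. For (b), apply $P_\tau$ to the inequality that defines $[F]$, and use $P_\tau\xi(x)=p_\tau*\xi(x)$ and $p_\tau*\omega\le C\omega$. For (c), couple the lists so that they agree off an event $B$ of probability $\delta$. We have $|1-\chi_Y|\le2\sum_{y\in Y}\xi(y)$ and
\[
\E[e^{\|Y\|/L};B]\le\delta+\E[e^{\|Y\|/L}-1],
\]
and likewise for $Y'$. Now apply (a).\qed

\subsection{The corrector}

Let $\tau'=\ell^{-10}\tau$ and $\tau''=\ell^{-20}\tau$. Let $\be$ be an independent exponential time of mean $\tau'$, and set
\[
\zeta=\tau''+\be+\tau,\qquad\Pi=\E P_\zeta,\qquad U=\E\int_0^\zeta P_sd\,ds.
\]
Then $\LL_0U=\Pi d-d$. In the voter model, the type of each site of $\cN$ at time $s$ is the initial type at the end of a walk from that site. Since $|d|\le1$ and $d(\underline0)=0$, the bounds (\ref{Ubd}) hold with
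\[
\kappa(y)=2\sum_{z\in\cN}\E\int_0^\zeta p_s(y-z)\,ds.
\]
As $\LL\xi(0)=\Delta_p\xi(0)+\e d$, the error in (\ref{sz}) is
\[
\Err=\big\{\e T\,\Pi d-f(p_\tau*\xi(0))\big\}+\e T(\LL-\LL_0)U.
\]
The last term is at most $\e^2T\sum_y\kappa(y)\sum_{z\in\cN}\xi(y+z)$ in absolute value. Its supremum and its seminorm are thus $O(\e^2T\tau)=O(\ell^{-17})$. Hence $|\Err|\le C\ell^3$, and Proposition \ref{stoss} will follow from
\begin{equation}\label{goal}
\big[\e T\,\Pi d-f(p_\tau*\xi(0))\big]\to0.
\end{equation}

Since $d$ vanishes at both traps, the sums of $\hat d(A)$ over even sets and over odd sets both vanish. Put $\mu=1-2p_\tau*\xi(0)$. Then $\mu^n=\E\chi_Y$ when $Y$ consists of $n$ independent samples of $p_\tau$. By (\ref{rw}), $\E\exp(\tau^{-1/2}\sup_{s\le\zeta}|X_s|)\le C$. By Jensen's inequality, any list of positions of boundedly many walks from $\cN$, at times up to $\zeta$, is therefore localized. In the next two paragraphs, errors in identities between functions of $\xi$ are measured in $[\,\cdot\,]$.

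\subsubsection{The case of odd sets}

Let $|A|$ be odd. By Theorem \ref{pot}, the probability of an annihilation during $(\tau'',\zeta]$ is at most
\[
\PP(|A_{\tau''}|\ge5)+\PP(|A_{\tau''}|\ge3)-\PP(|A_{3\tau}|\ge3)+\PP(\be>\tau)=o(\ell^{-3}),
\]
because $\log\tau''\sim\log3\tau\sim\ell$. At this cost in total variation, we may let the walks present at time $\tau''$ continue without annihilation. We may next move them all to the origin at time $\tau''+\be$. By (\ref{rw}), this changes the law of their positions at time $\zeta$ by $O(\sqrt{\tau'/\tau})=O(\ell^{-5})$. Lemma \ref{semi}(c) and Theorem \ref{pot} give
\[
\Pi\chi_A=\E\mu^{|A_{\tau''}|}+o(\ell^{-3})=\mu-K(A)\ell^{-3}\mu(1-\mu^2)+o(\ell^{-3}).
\]
Summing over $A$, we obtain
\begin{equation}\label{odd}
\sum_{|A|\text{ odd}}\hat d(A)\Pi\chi_A=\frac{\Theta_3}{4\ell^3}\,\mu(1-\mu^2)+o(\ell^{-3}).
\end{equation}

\subsubsection{The case of even sets}

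Here the terms have order $\ell^{-1}$, while their sum may have order $\ell^{-3}$. We must therefore show that they are multiples of one function, to high accuracy.

Let $X,X'$ be independent walks from $x,y$, with meeting time $\rho$. Put
\[
W_{x,y}=1-\E\chi_{(X_\be,X'_\be)},\qquad W=W_{0,0}.
\]
For $x\ne y$, the strong Markov property and the lack of memory of $\be$ give
\begin{equation}\label{pair}
\E P_\be(1-\chi_{\{x,y\}})=W_{x,y}-\E\big[W\circ\theta_{X_\rho};\,\rho\le\be\big].
\end{equation}
Let $|A|$ be even. We average (\ref{pair}) over $\{x,y\}=A_{\tau''}$ on the event $|A_{\tau''}|=2$. The event $|A_{\tau''}|\ge4$ has probability $O(\ell^{-6})$. Replacing $W_{x,y}$ by $W$ costs $O(\ell^{-5})$ by Lemma \ref{semi}(c), since $\sqrt{\tau''}\,\E\be^{-1/2}=O(\ell^{-5})$. Replacing $W\circ\theta_{X_\rho}$ by $W$ costs $O(\ell^{-5})$ by Lemma \ref{semi}(a) and localization. Thus
\[
\E P_{\be+\tau''}(1-\chi_A)=\beta(A)W+O(\ell^{-5}),\qquad
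\beta(A)=\E\big[\PP_{A_{\tau''}}(\rho>\be);\,|A_{\tau''}|=2\big].
\]

Let $\mathcal G(z)=\int_0^\infty e^{-t/(2\tau')}p_t(z)\,dt$, and let $\fa$ be the potential kernel of Section 4. The difference of two walks jumps at rate two, so $\PP_{\{x,y\}}(\rho>\be)=1-\mathcal G(x-y)/\mathcal G(0)$. By (\ref{rw}), $|p_t(0)-p_t(z)|\le C|z|t^{-3/2}$, whence
\[
|\fa(z)-\mathcal G(0)+\mathcal G(z)|\le C|z|\int_0^\infty\min\{1,t/\tau'\}\,t^{-3/2}dt\le\frac{C|z|}{\sqrt{\tau'}}.
\]
Together with (\ref{two}), this gives $\beta(A)=K(A)/\ell_*+O(\ell^{-5})$, where $\ell_*=2\pi\sigma^2\mathcal G(0)\sim\ell$ does not depend on $A$. By Lemma \ref{semi}(b),
\begin{equation}\label{even}
\sum_{|A|\text{ even}}\hat d(A)\Pi\chi_A=\frac{\Theta_2}{4\ell_*}\,P_\tau W+O(\ell^{-5}).
\end{equation}

Two independent walks from the origin meet during $[\be,\be+\tau]$ with probability at most
\[
\E\int_\be^{\be+2\tau}p_{2t}(0)\,dt\Big/\int_0^\tau p_{2t}(0)\,dt=O(\ell^{-1}\log\ell).
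\]
The two replacements made for odd sets therefore give $P_\tau W=1-\mu^2+o(1)$. We multiply (\ref{odd}) and (\ref{even}) by $\e T$, add them, and use (\ref{hyp}). Since $f(p_\tau*\xi(0))=\frac14(1-\mu^2)(a+b\mu)$, we obtain (\ref{goal}). Proposition \ref{stoss} is proved.\qed

\subsection{The martingale term}

The noise is small because neighbouring sites seldom disagree. A second corrector gives this fact an exponential form. Time is not rescaled in this subsection. Let $\tilde N^x$ be the compensated counting process of the flips at $x$.

\begin{lemma}\label{mart}
Let $0\le w_t(x)\le\e^{1/2}$ be deterministic, piecewise continuous in $t$ and zero for large $t$, with $\sup_t\|w_t\|_1<\infty$. Let $\phi$ be predictable with $|\phi|\le w$, and put $M=\sum_x\int_0^\infty\phi_t(x)\,d\tilde N^x_t$. Then, with $r=\e^{-1/4}$,
\[
\log\E e^M\le\frac C\ell\int_0^\infty\|w_t\|_2^2\,dt+C\int_0^r\|w_t\|_2^2\,dt.
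\]
\end{lemma}

\pf Put $I=\int_0^\infty\|w_t\|_2^2dt$ and $V_t(\xi)=5\sum_xw_t(x)^2c_0(x,\xi)$. We have $e^{2\phi}-1-2\phi\le5w^2$, and the flip rates are at most $c_0+\e$. The exponential supermartingale of $2M$ and the Cauchy--Schwarz inequality give
\[
(\E e^M)^2\le e^{5\e I}\,\E\exp\int_0^\infty V_t(\xi_t)\,dt.
\]
Let $\Gamma_t=\int_0^r(1-s/r)P_sV_{t+s}\,ds$. For almost every $t$,
\[
(\partial_t+\LL_0)\Gamma_t=-V_t+\frac1r\int_0^rP_sV_{t+s}\,ds.
\]
By duality and Theorem \ref{pot}, $P_sc_0(x,\cdot)\le C/\log(2+s)$. The supremum of the last term thus has time integral at most $CI/\ell$.

Let $g_t(y)=\sup_\xi|\Gamma_t(\xi^y)-\Gamma_t(\xi)|$. The argument for (\ref{Ubd}) shows that $g_t(y)\le Cr\e$ and $\int\|g_t\|_1dt\le CrI$. Moreover,
\[
e^{-\Gamma_t}\LL e^{\Gamma_t}\le\LL_0\Gamma_t+C\sum_y\big(\e g_t(y)+g_t(y)^2\big),
\]
and the sum has time integral at most $C\e r^2I\le CI/\ell$. The martingale
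\[
\exp\Big(\Gamma_t(\xi_t)-\Gamma_0(\xi_0)-\int_0^t\big(e^{-\Gamma_s}(\partial_s+\LL)e^{\Gamma_s}\big)(\xi_s)\,ds\Big)
\]
has mean one, and $\Gamma_t=0$ for large $t$. Hence $\log\E\exp\int V_t(\xi_t)dt\le\Gamma_0(\xi_0)+CI/\ell$. Finally, $\Gamma_0\le5\int_0^r\|w_t\|_2^2dt$.\qed

\subsection{Combining the estimates}

We now prove Theorem \ref{limit}. For $q=(t,x)\in[0,t_*+1]\times\Z^2$ and $0\le s\le t$, let
\[
J^q_s=p_{\tau+T(t-s)}(\cdot-x),\qquad\Xi_s(\xi)=\sum_yJ^q_s(y)\big(\xi(y)+\e U(\theta_y\xi)\big).
\]
Set $J^q_s=0$ for $s>t$. Let $M^q_s$ be the martingale part of $\Xi_s(\xi_{Ts})$ on $[0,t]$. Its integrand against $\tilde N$ is bounded by $J^q_s+\e\kappa*J^q_s$. Since $\partial_sJ^q_s=-T\Delta_pJ^q_s$, Proposition \ref{stoss} gives
\[
(\partial_s+T\LL)\Xi_s=\sum_yJ^q_s(y)f(p_\tau*\xi(y))+I_1+I_2,
\]
where $I_1=\sum_yJ^q_s(y)\Err(\theta_y\xi)$ and $I_2=\e\sum_y\partial_sJ^q_s(y)U(\theta_y\xi)$. By (\ref{rw}) and $L\le\ell^{-5}\sqrt T$,
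\begin{align*}
|I_1|&\le[\Err]+C\ell^3\|J^q_s-\omega*J^q_s\|_1\le[\Err]+C\ell^{-2}(t-s)^{-1/2},\\
|I_2|&\le\frac{C\e\tau T}{\tau+T(t-s)}.
\end{align*}
Both bounds have integral $o(1)$ over $[0,t]$. As $\e|U|=o(1)$, we find that, uniformly in $t'\le t$,
\begin{equation}\label{mild}
\sum_yJ^q_{t'}\xi_{Tt'}=\sum_yJ^q_0\xi_0+\int_0^{t'}\sum_yJ^q_s\,f(p_\tau*\xi_{Ts})\,ds+M^q_{t'}+o(1),
\end{equation}
with a deterministic bound on the error.

Take a grid of points $q$, with spacing $\tau/(T\ell^2)$ in $t$ and $\lceil\sqrt\tau/\ell\rceil$ in $x$. Given $t'\le t_*$ and $y\in\R^2$, put $q'=(t',\lfloor\sqrt Ty\rfloor)$, and choose an adjacent grid point $q=(t,x)$ with $t\ge t'$. Then $\|J^q_s-J^{q'}_s\|_1\le C/\ell$ for $s\le t'$, so we may replace $J^q$ by $J^{q'}$ in the three sums of (\ref{mild}).

We next replace the lattice kernels by the heat semigroup $S_t=e^{t\sigma^2\Delta/2}$. In the integral, the local central limit theorem allows this for $t'-s\ge1/\ell$, and the remaining times contribute $o(1)$. The initial term is $p_{Tt'}*(p_\tau*\xi_0)$, and the same theorem applies if $Tt'\ge\sqrt\tau$. For smaller $t'$, both this term and $S_{t'}u(0)(y)$ equal $u(0,y)+o(1)$, because $p_\tau*\xi_0$ has Lipschitz constant $C/\sqrt\tau$. Thus
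\[
u(t',y)=S_{t'}u(0)(y)+\int_0^{t'}S_{t'-s}f(u(s))(y)\,ds+\mathcal E(t',y),
\]
where $|\mathcal E(t',y)|\le\sup_s|M^q_s|+o(1)$. Also $|\mathcal E|\le C$, since all other terms are bounded.

Suppose that $\sup_s|M^q_s|\le\delta'$ for all grid points with $|x/\sqrt T-z|\le R'+1$. Then $|\mathcal E(t',y)|\le2\delta'+C|y-z|^2/R'^2$ everywhere. Gronwall's inequality, with the weight below, yields
\[
|u-v|(t',y)\le C\big(\delta'+(1+|y-z|^2)/R'^2\big),\qquad t'\le t_*.
\]
Fix $\delta'$ and $R'$ so that this is at most $\delta$ on $z+Q(R)$.

Choose $\cZ'\subseteq\cZ$, of size $n\ge c|\cZ|$, with mutual distances at least $2R'+3$. On the event of the theorem, each $z\in\cZ'$ has a nearby grid point $q_z=(t_z,x_z)$ and a sign such that $\pm M^{q_z}$ exceeds $\delta'$ at some time. Since $T/\tau\le2\ell^{23}$, there are at most $(C\ell^{50})^n$ choices of points and signs. Fix one. The points $x_z$ are at least $\sqrt T$ apart, so (\ref{rw}) and the semigroup property give
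\[
\Big\|\sum_zJ^{q_z}_s\Big\|_\infty\le\frac C\tau,\qquad
\Big\|\sum_zJ^{q_z}_s\Big\|_2^2\le\frac{Cn}T+\sum_z\frac{C\,\one\{s\le t_z\}}{\tau+T(t_z-s)}.
\]
Stop each signed martingale when it first exceeds $\delta'$, add them, and multiply by $\ell^{2/3}$. Since $\e\|\kappa\|_1\le1$, Lemma \ref{mart} bounds the exponential moment of the result by $\exp(Cn\ell^{1/3}\log\ell)$. The probability in the theorem is therefore at most
\[
\Big(C\ell^{50}\exp\big(-\delta'\ell^{2/3}+C\ell^{1/3}\log\ell\big)\Big)^n\le e^{-|\cZ|\sqrt\ell}.
\]
This proves Theorem \ref{limit}.\qed

\section{Extinction and coexistence}

It suffices to prove Theorem \ref{phase} along a subsequence of an arbitrary sequence of models with $\e\to0$. The constants $\Theta_2,\Theta_3$ are bounded. Choose $T$ so that $\sqrt T$ is an integer and
\[
\e T\sim\frac{\ell^3}{1+\ell^2|\Theta_2|},
\]
and pass to a subsequence on which (\ref{hyp}) holds. In case (i) we have $b>|a|$. Exchanging the types changes the sign of $\Theta_2$ and preserves $\Theta_3$. In case (ii) we may therefore suppose that
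\begin{equation}\label{neg}
a<0,\qquad a+b<0.
\end{equation}
We work in rescaled units. A set $B\subseteq\R^2$ is {\it empty at time $t$} if $\xi_{Tt}$ vanishes on $\sqrt TB\cap\Z^2$. We assume (\ref{neg}) in the next two subsections.

\subsection{Lemmas on empty regions}

For $x\in\Z^2$ and $0<\gamma\le1$, let $J^\gamma(y)=\exp\big(-\gamma(1+|y-x|^2/T)^{1/2}\big)$. By Taylor's formula and the symmetry of $p$,
\begin{equation}\label{weight}
T\Delta_pJ^\gamma\le C\gamma J^\gamma.
\end{equation}
The first lemma is a crude bound on the speed of the $1$s.

\begin{lemma}\label{speed}
Let $t\ge1$. Let $B,B'\subseteq\R^2$ be at distance at least $\ell^4t$, one of them lying in a square of side $e^t$. If the complement of $B$ is empty at time $0$, then $B'$ is empty throughout $[0,t]$ with probability at least $1-e^{-\ell^3t}$.
\end{lemma}

\pf From (\ref{weight}) and $|d|\le\sum_{z\in\cN}\xi(z)$, we get $\E\sum J^1\xi_{Ts}\le e^{C\ell^3s}\sum J^1\xi_0$. The site $x$ turns into a $1$ at a rescaled rate of at most $CT\sum J^1\xi$. So it holds a $1$ at some time of $[0,t]$ with probability at most
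\[
CTe^{C\ell^3t}\sum_y\xi_0(y)e^{-|x-y|/\sqrt T}.
\]
The sum over $x\in\sqrt TB'$ is at most $CT^3\exp(2t+C\ell^3t-\ell^4t/2)\le e^{-\ell^3t}$.\qed

Since $f'(0)=a+b<0$, there are $u_1,c_1>0$ such that
\begin{equation}\label{fneg}
f(v)\le-c_1v+C\one\{v>u_1\},\qquad0\le v\le1.
\end{equation}
The next lemma is a radial barrier of the kind used in \cite{AW}.

\begin{lemma}\label{barrier}
There are $t_*\ge1$ and a continuous function $V(t,y)>0$, decreasing in $t$, such that:
\begin{itemize}
\item $V(0,\cdot)\le u_1/2$ on $Q(1)$, and $V(0,\cdot)>1$ outside a compact set;
\item $V(t_*,y)<V(0,y-z)$ for all $y$ and all $z\in Q(1)$;
\item every $[0,1]$-valued solution $v$ of (\ref{pde}) with $v(0,\cdot)\le V(0,\cdot)$ satisfies $v\le V$.
\end{itemize}
\end{lemma}

\pf By (\ref{neg}), we can choose $e_0>a+b$ and $e_1>\max\{a-b,0\}$ with $e_0+e_1<0$. Put $a'=(e_0+e_1)/2<0$ and $b'=(e_0-e_1)/2<0$. The affine function $g(v)=a'+b'(1-2v)$ exceeds $a+b(1-2v)$ on $[0,1]$, and $g(1)>0$. If $m>1$ is close enough to $1$, then
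\[
f^*(v):=v(1-v/m)\,g(v/m)\ge f(v),\qquad0\le v\le1.
\]
Near $v=1$, this holds because $1-v/m\ge1-v$ and $g(v/m)\ge\max\{a+b(1-2v),0\}$. Elsewhere it follows by continuity, after division by $v$.

Let $\varphi(y)=|y|$ for $|y|\ge\Lambda$, and $\varphi(y)=(|y|^2+\Lambda^2)/(2\Lambda)$ otherwise. Then $\varphi\in C^{1,1}$, $|\nabla\varphi|\le1$ and $\Delta\varphi\le2/\Lambda$. With $\lambda=\sqrt{2|b'|}/\sigma$ and $\Lambda'\ge\Lambda$, set
\[
V=m\Phi,\qquad\Phi=(1+e^{-\psi})^{-1},\qquad\psi=\lambda(\varphi(y)-\Lambda')+a't/2.
\]
A computation shows that $\partial_tV-\frac{\sigma^2}2\Delta V-f^*(V)$ equals
\[
m\Phi(1-\Phi)\Big\{\frac{|a'|}2-\frac{\sigma^2\lambda}2\Delta\varphi+|b'|(1-|\nabla\varphi|^2)(1-2\Phi)\Big\}.
\]
Wherever $|\nabla\varphi|<1$ we have $\Phi\le1/2$. The expression is thus non-negative for large $\Lambda$, and the comparison principle gives the third property. The first holds for large $\Lambda'$. The second holds once $|a'|t_*>4\lambda$.\qed

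Let $\Psi(r,t)$ be the supremum, over initial configurations with $Q(r)$ empty, of the probability that $Q(3r)$ is not empty at time $t$.

\begin{lemma}\label{base}
With $r_0=\lceil\ell^2\rceil$ and $t_0=5r_0t_*$, we have $\Psi(r_0,t_0)\le e^{-\sqrt\ell/2}$.
\end{lemma}

\pf Call $(z,n)\in\Z^2\times\{0,1,\dots\}$ {\it low} if $u(nt_*,\cdot)\le V(0,\cdot-z)$. If $Q(r_0)$ is initially empty, then $(0,0)$ is low.

Suppose that $(z,n)$ is low. Apply Theorem \ref{limit} from time $nt_*$, with a large $R$ and a small $\delta$, together with Lemma \ref{barrier}. With conditional probability at least $1-e^{-\sqrt\ell}$, every $(z',n+1)$ with $z'\in z+Q(1)$ is low, and $u\le u_1$ on $[nt_*,(n+1)t_*]\times(z+Q(1))$. Here we used $u\le1$: lowness needs to be checked only on a compact set, where the strict inequality of Lemma \ref{barrier} leaves a fixed margin. By induction, outside an event of probability $Cr_0^3e^{-\sqrt\ell}$,
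\begin{equation}\label{low}
u\le u_1\quad\text{on }[4r_0t_*,t_0]\times Q(4r_0).
\end{equation}

Fix a site $x\in\sqrt TQ(3r_0)$, and put
\[
J=\omega*J^\gamma,\qquad\Xi(\xi)=\sum_yJ(y)\big(\xi(y)+\e U(\theta_y\xi)\big).
\]
Since $L/\sqrt T\to0$, both $J$ and $p_\tau*J$ are $(1+o(1))J^\gamma$, uniformly. The definition of the seminorm gives $|\sum_yJ(y)F(\theta_y\xi)|\le[F]\sum J\xi$. In particular $\Xi=(1+o(1))\sum J\xi$, so that $c\,\xi(x)\le\Xi\le CT$. By Proposition \ref{stoss}, (\ref{weight}) and (\ref{fneg}), we can fix $\gamma$ so small that
\[
T\LL\Xi\le-\frac{c_1}2\,\Xi+C\sum_yJ(y)\one\{p_\tau*\xi(y)>u_1\}.
\]
While $u\le u_1$ on $Q(4r_0)$, the last sum is at most $CTe^{-\gamma r_0/2}$. Apply optional stopping to $e^{c_1s/2}\Xi(\xi_{Ts})$, from time $4r_0t_*$ until $t_0$ or the first violation of (\ref{low}). We obtain
\[
\PP\big(\xi_{Tt_0}(x)=1\text{ and (\ref{low}) holds}\big)\le CTe^{-cr_0}.
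\]
There are at most $CTr_0^2$ sites $x$. Since $\log T\sim\ell$ and $r_0\ge\ell^2$, the lemma follows.\qed

\subsection{The case of extinction}

We use a multiscale argument of a standard type, in which failure on one scale requires two failures on the scale below. Let
\[
n_0=2\lceil\ell^5\rceil,\quad n_j=2^jn_0,\quad r_{j+1}=n_jr_j,\quad t_{j+1}=(n_j+n_0)t_j,\quad\Psi_j=\Psi(r_j,t_j).
\]
Since $\prod_j(1+2^{-j})<\infty$, we have $2^j\ell^2\le r_j\le t_j\le Cr_j$. In particular, $\ell^4t_j\le n_0r_j/2$.

A {\it step of level $j$} starts from an empty square $Q(R)$, with $R$ an integer and $r_{j+1}/2\le R\le5r_{j+2}$, and lasts for time $t_j$. It {\it succeeds} if $Q(R+2r_j)$ is empty at its end. It is {\it tame} if $Q(R-n_0r_j/2)$ is empty throughout. We can cover $Q(R+2r_j)$ by $C(R/r_j)^2$ squares $z+Q(3r_j)$, with integer points $z\in Q(R-r_j)$. By this and Lemma \ref{speed}, conditionally on the past,
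\begin{equation}\label{step}
\PP(\text{no success})\le C(R/r_j)^2\Psi_j,\qquad\PP(\text{not tame})\le e^{-\ell^3t_j}.
\end{equation}

Start from $R=r_{j+1}$, and make $n_j+n_0$ steps of level $j$. Increase $R$ by $2r_j$ after a success, and decrease it by $n_0r_j/2$ after a failure. Stop at the second failure, or at a step that is not tame. If we never stop, the final radius is at least
\[
r_{j+1}+2r_j(n_j+n_0-1)-n_0r_j/2\ge3r_{j+1}.
\]
All radii are at most $5r_{j+1}$, so the Markov property and (\ref{step}) give
\[
\Psi_{j+1}\le Cn_j^6\Psi_j^2+2n_je^{-\ell^3t_j}.
\]
By Lemma \ref{base} and induction, for small $\e$,
\begin{equation}\label{allj}
\Psi_j\le n_j^{-10}\quad\text{for all }j.
\end{equation}
We fix such an $\e$ from now on.

Suppose first that there are finitely many $1$s. For large $j$, they lie in $Q(r_j/2)$. The squares $z+Q(r_j)$ with $z\in2r_j\Z^2\setminus\{0\}$ are then empty, and the corresponding squares $z+Q(3r_j)$ cover the plane. By Lemma \ref{speed}, the complement of $Q(n_0r_j)$ is empty at time $t_j$, except with probability $e^{-\ell^3t_j}$. So a $1$ remains at time $t_j$ with probability at most $Cn_0^2\Psi_j+e^{-\ell^3t_j}$. This tends to zero as $j\to\infty$, and the $1$s die out.

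Suppose next that $Q(r_1)$ is empty. For $j=0,1,\dots$ in turn, make $n_jn_{j+1}$ steps of level $j$, starting from $R=r_{j+1}$. If they all succeed, then $Q(r_{j+2})$ is empty and the next level can begin. By (\ref{step}) and (\ref{allj}), all steps of all levels are successful and tame, except with probability
\[
\sum_j\big(Cn_j^6\Psi_j+2n_j^2e^{-\ell^3t_j}\big)\le\frac12.
\]
On this event, a step from radius $R$ keeps $Q(R/2)$ empty. It also ends by time $CR$, since $t_j\le Cr_j$ and the $r_j$ grow at least geometrically. Hence, for some $c>0$, the square $Q(ct)$ is empty at every time $t$.

Let $E$ be the event that, for each $c'<c$, the square $Q(c't)$ is empty at all large times $t$. It is invariant under shifts of space and time. All flip rates are at most $2$, and a $1$ with a $0$ among its $p$-neighbours flips at a rate bounded below. By irreducibility, any $0$ can thus empty a translate of $Q(r_1)$ in unit time, with a probability bounded below independently of the configuration. So $\inf_{\xi\ne\underline1}\PP_\xi(E)>0$. By L\'evy's zero-one law, $E$ occurs almost surely on the event that $\underline1$ is never reached. This proves Theorem \ref{phase}(ii).\qed

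\subsection{The case of coexistence}

Let $b>|a|$ and $u^*=(a+b)/(2b)$. We use the following result of Aronson and Weinberger \cite{AW}. Suppose that $g\in C^1[0,1]$ vanishes at $0$ and $1$, is positive between them, and has $g'(0)>0$. Then every non-zero $[0,1]$-valued solution of $\partial_tv=\frac{\sigma^2}2\Delta v+g(v)$ tends to $1$ locally uniformly. We apply this on $[0,u^*]$ and, after reflection, on $[u^*,1]$. By comparison, every $[0,1]$-valued solution of (\ref{pde}) other than $0$ and $1$ tends to $u^*$ locally uniformly.

Fix $0<\delta<\frac12\min\{u^*,1-u^*,\eta\}$. For $z\in\Z$, regarded as a point of the first axis, call $(z,n)$ {\it mixed} if $|u(nt_*,\cdot)-u^*|\le\delta$ on $z+Q(1)$. We choose $t_*$ by comparison with the solutions that start from $\delta\one_{Q(1)}$ and $1-\delta\one_{Q(1)}$. It is taken so that a solution which starts within $\delta$ of $u^*$ on $Q(1)$ is within $\delta/2$ of $u^*$ on $Q(2)$ at all times $t\ge t_*$.

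Call $(z,n)$ {\it closed} if, somewhere in $[nt_*,(n+1)t_*]\times(z+Q(2))$, the density $u$ differs by more than $\delta/2$ from the solution started from $u(nt_*,\cdot)$. If $(z,n)$ is mixed and not closed, then $(z\pm1,n+1)$ are mixed. By Theorem \ref{limit} and the Markov property, any $m$ given points are all closed with probability at most $e^{-m\sqrt\ell}$.

This bound is all that the contour argument for oriented percolation uses \cite[Appendix]{Du}. Indeed, a finite cluster of a given point has a boundary of some length $m$, there are at most $C^m$ such boundaries, and each forces at least $cm$ specified points to be closed. Applying the argument forwards and backwards in time gives two conclusions.
\begin{itemize}
\item If $(0,0)$ is mixed, then with probability $1-o(1)$ there is a mixed point at every level $n$.
\item If every $(z,0)$ is mixed, then $(0,n)$ is mixed with probability $1-o(1)$, uniformly in even $n$.
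\end{itemize}

With positive probability, a single $1$ fills $Q(1)$ while the complement of $Q(2)$ stays empty. By comparison and Theorem \ref{limit}, the density on $Q(1)$ is then within $\delta$ of $u^*$ at a fixed later time, with probability $1-o(1)$. The first conclusion shows that the $1$s survive. The same argument applies to the $0$s.

Now start from a uniformly random translate of a fixed periodic configuration whose density is within $\delta/2$ of $u^*$. For small $\e$, every $(z,0)$ is mixed. The second conclusion, and Theorem \ref{limit} over a further time in $[t_*,3t_*]$, show that
\[
\inf_{t\ge t_*}\PP\big(|u(t,0)-u^*|\le\delta\big)\ge1-o(1).
\]
The process is Feller, so any limit point of the time averages of its law is stationary. Such a limit is translation invariant, and gives mass $1-o(1)$ to the closed set $\{|p_\tau*\xi(0)-u^*|\le\delta\}$. Remove its atoms at the two traps, and normalize. The result is stationary and translation invariant, so both types almost surely occupy infinitely many sites. Its density is within $\delta+o(1)$ of $u^*$. This proves Theorem \ref{phase}(i).\qed

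\subsection{Evaluating the constants}

Let $D_{x,y}=\one\{\xi(x)\ne\xi(y)\}$. By (\ref{two}), $K(\{x,y\})=2\pi\sigma^2\fa(x-y)$. A term $D_{x,y}$ in $d$ therefore contributes $4\pi\sigma^2\fa(x-y)$ to $\Theta_2$. Let $e_1,e_2,e_3$ be independent with law $p$. Since $\Delta_p\fa=\one_{\{0\}}$ and $p(0)=0$,
\begin{equation}\label{steps}
\E\fa(e_1)=\E\fa(e_1+e_2)=1,\qquad\E\fa(e_1+e_2+e_3)=1+1/k.
\end{equation}

\noindent{\bf Proof of Corollary \ref{LV}} Here
\[
\e d=(\alpha_0-1)(1-\xi(0))\varrho_1(0)^2-(\alpha_1-1)\xi(0)\varrho_0(0)^2.
\]
The even part is $\frac14(\alpha_0-\alpha_1)\E[D_{0,e_1}+D_{0,e_2}-D_{e_1,e_2}]$. Up to terms of degree one, the odd part is $\frac14(\bar\alpha-1)\E\chi_{(0,e_1,e_2)}$. Hence $\e\Theta_2=\pi\sigma^2(\alpha_0-\alpha_1)$ and $\e\Theta_3=\bar K(1-\bar\alpha)$, and Theorem \ref{phase} applies.\qed

\noindent{\bf Proof of Corollary \ref{game}} After rescaling $\e$, we may assume that $|G_{ij}|\le1/2$, so that $|h|\le1$. With $y=e_1$, $z=e_1+e_2$ and $y'=e_3$,
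\[
d=\E\big[G_{\xi(y)\xi(z)}\,(\xi(y)-\xi(y'))\big]+O(\e).
\]
The even part of the expression in brackets is
\[
\tfrac14(G_{10}-G_{01})(D_{y,z}+D_{y,y'}-D_{z,y'})+\tfrac14(G_{11}-G_{00})(D_{y,y'}+D_{z,y'}-D_{y,z}).
\]
By (\ref{steps}), $\Theta_2=\pi\sigma^2\Sigma/k+O(\e)$. Since $\Theta_3$ is bounded, Theorem \ref{phase}(ii) applies when $\Sigma\ne0$.\qed

\section{Potential theory for annihilating walks}

It remains to prove the asymptotics that define (\ref{K}), and the refinement used for even sets. The potential kernel $\fa(x)=\int_0^\infty(p_t(0)-p_t(x))\,dt$ is non-negative and satisfies \cite[Section 4.4]{LL}
\begin{equation}\label{akernel}
\fa(0)=0,\qquad\Delta_p\fa=\one_{\{0\}},\qquad\fa(x)=\frac{\log|x|}{\pi\sigma^2}+\text{const}+O(|x|^{-1}).
\end{equation}
For a set or list $B=(x_1,\dots,x_n)$, put $H(B)=\prod_{i<j}\fa(x_i-x_j)$.

\begin{theorem}\label{pot}
Let $A$ be finite, let $2\le n\le|A|$ have the parity of $|A|$, and put $m=\binom n2$. Then $(\log t)^m\,\PP(|A_t|\ge n)$ has a finite limit as $t\to\infty$. If $|A|$ is even, then
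\begin{equation}\label{two}
\E\big[H(A_t);\,|A_t|=2\big]=\frac{K(A)}{2\pi\sigma^2}+O\big((\log t)^{-5}\big).
\end{equation}
\end{theorem}

The existence of the limit for $n=|A|$ is due to Cox, Merle and Perkins \cite{CMP}, and extensions to coalescing walks appear in \cite{CP2}. We include a proof of the form that we need.

\medskip
\pf We use downward induction on $n$. Let $X^i$ be the independent walks from which $A_t$ is built, continued for all time. Put
\[
q(t)=\PP(|A_t|\ge n),\qquad g(t)=\E[H(A_t);\,|A_t|=n].
\]

\noindent{\bf Step 1.} Let $\rho$ be the first time at which $|A_t|=n$. Either $\rho=0$, or the induction hypothesis gives $\PP(\rho>t)\le C(\log t)^{-m-5}$, since $\binom{n+2}2\ge m+5$. The variable $Z=\sup_{t,i}(2+|X^i_t|)/(2+t)$ has all moments. When $|A_t|=n$,
\begin{equation}\label{Hbd}
H(A_t)\le C\big(\log(2+t)+\log Z\big)^m.
\end{equation}
Integrating the tail of $\rho$, and using H\"older's inequality for the term in $Z$, we find that
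\begin{equation}\label{tail}
\E H(A_\rho)<\infty,\qquad\E[H(A_\rho);\,\rho>t]\le C(\log t)^{-5}.
\end{equation}

\noindent{\bf Step 2.} Outside an event of probability $O((\log t)^{-4m})$, all distances $|X^i_t-X^j_t|$ with $i\ne j$ lie between $\sqrt t(\log t)^{-2m}$ and $\sqrt t(\log t)^{2m}$. By (\ref{Hbd}) and the Cauchy--Schwarz inequality, the exceptional event contributes $o(1)$ to $g(t)$. From (\ref{akernel}) and the bound on $\PP(\rho>t)$, we deduce that
\begin{equation}\label{gq}
g(t)=(1+o(1))\Big(\frac{\log t}{2\pi\sigma^2}\Big)^mq(t)+o(1).
\end{equation}
It is thus enough to show that $g$ converges.

\medskip
\noindent{\bf Step 3.} Let $\mathbb A$ be the generator of $n$ independent walks. Since $H$ vanishes when two of its arguments coincide, Dynkin's formula gives
\begin{equation}\label{dynkin}
g(t)=\E[H(A_\rho);\,\rho\le t]+\int_0^t\E[\mathbb AH(A_s);\,|A_s|=n]\,ds.
\end{equation}
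For $n=2$, the integrand vanishes by (\ref{akernel}). Both assertions then follow from (\ref{tail}) and (\ref{gq}).

For $n\ge3$, expand the change of $H$ under a jump of $x_i$ in terms of the increments of its factors. At distinct points, the terms with one increment have mean zero. An increment of $\fa(x_i-x_j)$ is $O((1+|x_i-x_j|)^{-1})$. Hence
\[
|\mathbb AH(B)|\le C\log^{m-2}(2+\operatorname{diam}B)\sum_{i,j,k\text{ distinct}}\frac1{(1+|x_i-x_j|)(1+|x_i-x_k|)}.
\]
The event $Z>s$ contributes $O(s^{-2})$ to the integrand of (\ref{dynkin}). On its complement, the logarithmic factor is $O(\log^{m-2}s)$. We bound the indicator of $|A_s|=n$ by that of $|A_{s/2}|\ge n$, and sum over all triples of the independent walks. Condition on the past at time $s/2$ and on $X^i_s$. The two remaining factors are then independent, and each has mean at most $Cs^{-1/2}$, because $p_{s/2}\le C/s$. By (\ref{gq}), the integrand is thus bounded in absolute value, for large $s$, by
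\[
\frac{C\,q(s/2)\log^{m-2}s}s+\frac C{s^2}\le\frac{C\,(1+g(s/2))}{s\log^2s}.
\]
The function $1/(s\log^2s)$ is integrable at infinity. Gronwall's inequality, applied to the running maximum of $g$, shows that $g$ is bounded. The integral in (\ref{dynkin}) then converges absolutely, and so $g$ converges.\qed

\end{document}
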